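\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\KK{\mathbb K}
\newcommand\VV{\mathbb V}
\newcommand\cB{\mathcal B}
\newcommand\cO{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cV{\mathcal V}
\newcommand\gt{\mathfrak t}
\newcommand\sD{\mathsf D}
\newcommand\Mbar{\overline M}
\newcommand\ev{\operatorname{ev}}
\newcommand\Eu{\operatorname{Eu}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Tr{\operatorname{Tr}}

\begin{document}

\title{Quantum cohomology of exotic Springer resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be an irreducible root system, possibly non-reduced. We prove that the Heckman--Opdam hypergeometric system of $\Sigma$, with all its multiplicities independent, is the equivariant quantum differential equation of a homogeneous Calabi--Yau vector bundle over a flag variety. For $\Sigma=BC_n$ this bundle is Kato's exotic Springer resolution, and the two equations are matched by a change of variables of degree $2^n$. The quantum cohomology of the resolution of the usual exotic nilpotent cone is obtained as a limit.
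\end{abstract}

\maketitle

\section{Introduction}

This paper computes the equivariant quantum cohomology of the varieties that replace the Springer resolution when the parameters of the Hecke algebra are unequal. The answer realizes every Heckman--Opdam system as a quantum differential equation. Such a realization was known for reduced root systems with equal multiplicities \cite{BMO}.

\subsection{Springer bundles}\label{bundles}

Let $G$ be a complex simple, simply connected group, with maximal torus $T$, Borel subgroup $B\supset T$, Weyl group $W$, root system $R$ and flag variety $\cB=G/B$. We take the roots of $B$ to be negative. A weight $\lambda$ gives a line bundle $\cO(\lambda)$, whose equivariant first Chern class is also written $\lambda$. The group $H_2(\cB,\mathbb Z)$ is the coroot lattice, and the tangent bundle has Chern roots $\alpha\in R_+$.

We attach to each root $\alpha$ a bundle $E_\alpha$, scaled by an auxiliary torus $A$, with equivariant Euler class $\varphi_\alpha$. There are two cases.

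\smallskip\noindent
\emph{The ordinary case.} The group $G$ is arbitrary. The torus $A$ has one equivariant parameter $t_\alpha$ for each $W$-orbit of roots, and
$$
E_\alpha=\cO(-\alpha),\qquad \varphi_\alpha=t_\alpha-\alpha .
$$

\noindent
\emph{The exotic case.} Here $G=Sp_{2n}$, with simple roots $x_1-x_2,\dots,x_{n-1}-x_n,\,2x_n$, and $A$ has parameters $t,t_0,t_1$. For short roots $E_\alpha$ is as above, with $t_\alpha=t$. For long roots
$$
E_\alpha=\cO(-\alpha/2)^{\oplus2},\qquad
\varphi_\alpha=(t_0-\alpha/2)(t_1-\alpha/2).
$$

A \emph{Springer bundle} is the total space $X$ of a $G\times A$-equivariant vector bundle $E$ on $\cB$ whose class in equivariant $K$-theory is $\sum_{\alpha>0}E_\alpha$. It satisfies $c_1(X)=0$. Its equivariant cohomology is the polynomial ring
$$
P=H^*_{G\times A}(X)=\Sym(\gt^*)\otimes H^*_A(pt),
$$
graded so that linear forms have degree $1$.

\subsection{The exotic Springer resolution}

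For $G=Sp_{2n}$, Kato \cite{Kato} introduced the representations
$$
\VV_\ell=(\CC^{2n})^{\oplus\ell}\oplus(\Lambda^2\CC^{2n})/\CC,\qquad \ell=0,1,2,
$$
and the varieties $X_\ell=G\times_B\VV_\ell^+$. Here $\VV_\ell^+$ is the sum of the weight spaces whose weight is a positive multiple of a root of $B$. For $\ell=1,2$, the variety $X_\ell$ resolves the null cone of $\VV_\ell$. The convolution algebra of $X_2$ in $K$-theory is the affine Hecke algebra of type $C_n^{(1)}$ with three parameters. With $A$ scaling the three summands of $\VV_2$, the variety $X_2$ is a Springer bundle of the exotic kind.

In the ordinary case one may take $E=\bigoplus E_\alpha$. When all $t_\alpha$ are equal, its invariants are those of $T^*\cB$. Bundles with two independent scalings appear in characteristics $2$ and $3$ in Antor's construction of two-parameter affine Hecke algebras \cite{Antor}. We work over $\CC$ throughout.

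\subsection{Quantum multiplication}

The fixed locus $X^A=\cB$ is compact, so the pairing $(\cdot\,,\cdot)$ on $P$ and the Gromov--Witten invariants of $X$ are defined by localization. Quantum multiplication by a divisor $\lambda\in\gt^*$ has the form
\begin{equation}\label{defZ}
\lambda\circ{}=\lambda+\sum_{\beta>0}(\lambda,\beta)\,q^\beta Z_\beta,
\qquad
(Z_\beta\gamma_1,\gamma_2)=\langle\gamma_1,\gamma_2\rangle^X_{0,2,\beta}.
\end{equation}
We regard $q^\beta$ as a character of the dual torus $T^\vee$.

\subsection{Main result}\label{main}

For a root $\alpha$ put $\partial_\alpha=\alpha^{-1}(1-s_\alpha)$. Let $R'=R$ in the ordinary case and $R'=\{x_i-x_j\}$ in the exotic case, and let $W'$ be the Weyl group of $R'$. For simple $\alpha\in R'$ set
$$
\sigma_\alpha=1+\varphi_\alpha\partial_\alpha=s_\alpha+t_\alpha\partial_\alpha .
$$
These operators satisfy the Coxeter relations of $W'$. They come from the polynomial representation of the graded Hecke algebra \cite{Lusztig}. We write $\sigma_w$ for the resulting action of $w\in W'$ on $P$, and $\sigma_\alpha$ for that of any reflection $s_\alpha\in W'$. Define
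$$
K_\alpha=t_\alpha(\sigma_\alpha-1),\qquad\alpha\in R'_+ .
$$
In the exotic case we write $\sigma_{ij}$ for the action of a transposition, with $\sigma_{ii}=1$. For the remaining positive roots we define
$$
K_{2x_i}=K_i=\sigma_{in}\,(t_0-x_n)(t_1-x_n)\,\partial_{2x_n}\,\sigma_{in},
\qquad K_{x_i+x_j}=0 .
$$

\begin{thm}\label{formula}
On every Springer bundle,
\begin{equation}\label{mainf}
\lambda\circ{}=\lambda+\sum_{\alpha\in R_+}(\lambda,\alpha^\vee)\,
\frac{q^{\alpha^\vee}}{1-q^{\alpha^\vee}}\,K_\alpha .
\end{equation}
\end{thm}

Divisors generate the quantum ring, so the theorem determines the whole product; see Theorem \ref{detailed}. In the exotic case let $q_i$ be the variable attached to the coroot of $2x_i$. Then \eqref{mainf} reads
\begin{equation}\label{exoticf}
x_i\circ{}=x_i+t\sum_{j>i}\frac{q_i(\sigma_{ij}-1)}{q_j-q_i}
+t\sum_{j<i}\frac{q_j(\sigma_{ij}-1)}{q_j-q_i}+\frac{q_i}{1-q_i}K_i .
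\end{equation}
The coroots of the roots $x_i+x_j$ are effective classes, but their total contribution is zero.

\subsection{The quantum connection}\label{dictionary}

Let $d_\lambda$ be the invariant vector field on $T^\vee$ with $d_\lambda q^\beta=(\lambda,\beta)q^\beta$. The quantum connection is $\nabla_\lambda=d_\lambda-\lambda\circ{}$.

A root system $\Sigma\subset\gt$ with $W$-invariant multiplicities $k$ defines the operator
\begin{equation}\label{HO}
L(k)=\Delta+\sum_{\beta\in\Sigma_+}k_\beta\coth(\beta/2)\,\eth_\beta
\end{equation}
on $\gt^*$. Here $\Delta$ is the Laplacian of an invariant form, and $\eth_\beta$ is the derivative in the direction dual to $\beta$. The Heckman--Opdam system \cite{HO,Opdam} is the joint eigenvalue problem for $L(k)$ and its commuting integrals. It is gauge equivalent to the trigonometric Calogero--Moser system.

In the ordinary case we take
\begin{equation}\label{dict1}
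\Sigma=R^\vee,\qquad k_{\alpha^\vee}=-t_\alpha,\qquad q^\beta=e^{-\beta}.
\end{equation}
In the exotic case let $u_1,\dots,u_n$ be the basis dual to $x_1,\dots,x_n$. We take $\Sigma=BC_n$ and
\begin{equation}\label{dict2}
\begin{gathered}
k_{u_i}=2t_1+1,\qquad k_{2u_i}=-t_0-t_1-\tfrac12,\qquad k_{u_i\pm u_j}=-t,\\
q_i=-\frac1{\sinh^2(u_i/2)} .
\end{gathered}
\end{equation}
In both cases put $\rho(k)=\frac12\sum_{\beta\in\Sigma_+}k_\beta\beta$ and $\varrho=-\rho(k)$.

\begin{thm}\label{qde}
Specialize the equivariant parameters to a point $(a,t)$ of $\operatorname{Lie}(T\times A)$ at which no $\varphi_\alpha$, $\alpha\in R$, vanishes. Then
$$
\psi\longmapsto q^{-\varrho}\,(1,\psi)
$$
is an isomorphism from local flat sections of $\nabla$ to local solutions of the Heckman--Opdam system of $(\Sigma,k)$ with spectral parameter $-a$.
\end{thm}

Every irreducible root system and every multiplicity function occurs in \eqref{dict1} or \eqref{dict2}. A version for $D$-modules, with no condition on the parameters, is Theorem \ref{detailed}.

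\subsection{The K\"ahler moduli space}

Let $U\subset T^\vee$ be the complement of the poles of \eqref{mainf}. In the ordinary case it is the regular part of the torus. In the exotic case
$$
U=\{q\in(\CC\setminus\{0,1\})^n:\ q_i\ne q_j\text{ for }i\neq j\}.
$$
This set is not stable under $q_i\mapsto q_i^{-1}$ when $n\geq2$. By \eqref{dict2}, it is the quotient of the regular part of the $BC_n$ torus by the group $(\mathbb Z/2)^n$ of sign changes. So only the subgroup $S_n\subset W$ remains visible on the K\"ahler variables.

\subsection{The confluent limit}

The variety $X_1$ resolves what is usually called the exotic nilpotent cone. It is not Calabi--Yau. We obtain its quantum cohomology, and that of $X_0$, by sending parameters to infinity.

\begin{thm}\label{limit}
For $\ell=0,1$, quantum multiplication by $x_i$ on $X_\ell$ is given by \eqref{exoticf} with the last term replaced by
$$
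q_i\,\sigma_{in}\,(t_0-x_n)^\ell\,\partial_{2x_n}\,\sigma_{in}.
$$
\end{thm}

\subsection{Reduction to simple roots}

The operators $Z_\beta$ are self-adjoint and have degree $1$. We show that they preserve $P$, even when $X$ is not proper over an affine variety. If $\beta$ is a multiple of a simple coroot, $Z_\beta$ is computed on a single $\PP^1$.

For other $\beta$, commutativity of the quantum product determines $Z_\beta$ from lower degrees, up to a term $b\,\partial_\alpha$ with $b$ a quadratic polynomial. Self-adjointness forces $b$ to have at least $\ell(s_\alpha)$ linear factors. Since a non-simple reflection has length at least $3$, this term vanishes.

\subsection{Related work}

Kim \cite{Kim} identified the quantum differential equation of $\cB$ with the Toda system. Braverman, Maulik and Okounkov \cite{BMO} proved Theorems \ref{formula} and \ref{qde} for $T^*\cB$, that is, in the ordinary case with equal parameters. Their result was extended to $T^*(G/P)$ by Su \cite{Su} and developed further in \cite{LSX,CCCL}.

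The proof in \cite{BMO} uses the holomorphic symplectic form and its deformations, which are not available here. Three of its ingredients do carry over: a degree count that reduces the problem to rank one, the use of the unit as a cyclic vector in Section \ref{hyper}, and the limit argument in Section \ref{conf}. The idea of characterizing a quantum product by commutativity and a few initial terms appears, for $\cB$ itself, in work of Mare \cite{Mare}.

In the ordinary case, \eqref{mainf} is the affine KZ connection of Cherednik \cite{Cher1}. Its relation to the Heckman--Opdam system is due to Matsuo \cite{Matsuo} and Cherednik \cite{Cher2}. The connection \eqref{exoticf} is of the kind attached by Etingof, Gan and Oblomkov \cite{EGO} to degenerate generalized double affine Hecke algebras. Operators such as $K_n$ occur in the theory of Wilson polynomials \cite{Groe}. The algebraic coordinates in \eqref{dict2} are classical for the $BC_n$ system \cite{BO}. What is new here is the identification of these connections with Gromov--Witten invariants.

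\subsection{Organization of the paper}

Section \ref{algebra} shows that the operators on the right of \eqref{mainf} are self-adjoint and commute. Section \ref{GW} proves that $Z_\beta$ preserves $P$. These facts are combined in Section \ref{proof} to prove Theorem \ref{formula}. Section \ref{hyper} treats the Heckman--Opdam system and Section \ref{conf} the confluent limit.

\section{Hecke operators and commuting families}\label{algebra}

This section is purely algebraic. We write $M_\lambda$ for the right side of \eqref{mainf}.

\subsection{The pairing}

Let $\KK$ be the fraction field of $P$, and let $\Tr=\sum_{w\in W}w$ be the trace of $\KK$ over $\KK^W$. Put $\delta=\prod_{\alpha>0}\alpha$ and $\varphi=\prod_{\alpha>0}\varphi_\alpha$. Localization on $\cB$ gives
$$
(f,g)=\int_\cB\frac{fg}{\varphi}=\Tr\frac{fg}{\delta\varphi}.
$$
This is a nondegenerate symmetric form on $\KK$ over $\KK^W$. Note that $w(\varphi_\alpha)=\varphi_{w\alpha}$.

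\begin{lem}\label{adjoint}
Let $\alpha\in R_+$ and $b\in P$.
\begin{enumerate}
\item The operator $b\,\partial_\alpha$ is self-adjoint if and only if $b/\varphi$ is $s_\alpha$-invariant.
\item If $b\,\partial_\alpha$ is self-adjoint and $b\neq0$, then $\deg b\geq\ell(s_\alpha)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $s=s_\alpha$ and $v=b/(\alpha\delta\varphi)$. Then
$$
(b\partial_\alpha f,g)-(f,b\partial_\alpha g)
=\Tr\big(v\,f\,s(g)-v\,s(f)\,g\big)=\Tr\big((s(v)-v)\,s(f)\,g\big).
$$
This vanishes for all $f,g$ exactly when $s(v)=v$. Since $\alpha\delta$ is $s$-invariant, (1) follows.

Let $I=\{\gamma>0:s\gamma<0\}$, a set of $\ell(s)$ elements. The reflection $s$ permutes $R_+\setminus I$ and maps $I$ onto $-I$. So the condition in (1) is
$$
b\prod_{\gamma\in I}\varphi_{-\gamma}=s(b)\prod_{\gamma\in I}\varphi_\gamma .
$$
Each linear factor of $\prod\varphi_\gamma$ is a parameter of $A$ minus a positive multiple of a positive root. Each linear factor of $\prod\varphi_{-\gamma}$ is a parameter plus such a multiple. The two products are therefore coprime, and $\prod_{\gamma\in I}\varphi_\gamma$ divides $b$.
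\end{proof}

\begin{lem}\label{Kprops}
Each $K_\alpha$ is a self-adjoint $P^W$-linear endomorphism of $P$, homogeneous of degree $1$, with $K_\alpha(1)=0$.
\end{lem}

\begin{proof}
For simple $\alpha$ the polynomial $\varphi/\varphi_\alpha$ is $s_\alpha$-invariant, so $\varphi_\alpha\partial_\alpha$ is self-adjoint. This proves the lemma for simple roots. It also shows that the generators $\sigma_\alpha$ are self-adjoint involutions. Hence every $\sigma_w$ is orthogonal. It is also $P^W$-linear, has degree $0$ and fixes $1$. Every nonzero $K_\alpha$ is conjugate by some $\sigma_w$ to the operator of a simple root.
\end{proof}

\subsection{The affine KZ connection}

The Leibniz rule for $\partial_\alpha$ gives, for simple $\alpha\in R'$,
\begin{equation}\label{hecke}
\sigma_\alpha\,\lambda\,\sigma_\alpha=s_\alpha(\lambda)+t_\alpha(\lambda,\alpha^\vee)\,\sigma_\alpha .
\end{equation}
Set
$$
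N_\lambda=\lambda+\sum_{\alpha\in R'_+}t_\alpha(\lambda,\alpha^\vee)
\frac{q^{\alpha^\vee}}{1-q^{\alpha^\vee}}\,\sigma_\alpha .
$$
The next statement is Cherednik's \cite{Cher1}. We include a proof in our conventions.

\begin{lem}\label{AKZ}
The operators $N_\lambda$, $\lambda\in\gt^*$, commute.
\end{lem}

\begin{proof}
Put $c_\alpha=(1+q^{\alpha^\vee})/(1-q^{\alpha^\vee})$. Then $N_\lambda=\tilde\lambda+S_\lambda$, where
$$
\tilde\lambda=\lambda-\frac12\sum_{\alpha\in R'_+}t_\alpha(\lambda,\alpha^\vee)\sigma_\alpha,
\qquad
S_\lambda=\frac12\sum_{\alpha\in R'_+}t_\alpha(\lambda,\alpha^\vee)c_\alpha\sigma_\alpha .
$$
By \eqref{hecke}, $\sigma_w\tilde\lambda\sigma_w^{-1}=\widetilde{w\lambda}$. Since $c_{-\alpha}=-c_\alpha$, we also have $\sigma_wS_\lambda(q)\sigma_w^{-1}=S_{w\lambda}(wq)$.

Fix $\lambda,\mu$. The vector $\nu_\alpha=(\mu,\alpha^\vee)\lambda-(\lambda,\alpha^\vee)\mu$ is fixed by $s_\alpha$, so
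$$
[\tilde\lambda,S_\mu]+[S_\lambda,\tilde\mu]
=\frac12\sum_\alpha t_\alpha c_\alpha[\tilde\nu_\alpha,\sigma_\alpha]=0 .
$$
The terms of $[S_\lambda,S_\mu]$ that contain $c_\alpha$ add up to $\frac12t_\alpha c_\alpha[S_{\nu_\alpha},\sigma_\alpha]$. On the divisor $q^{\alpha^\vee}=1$ we have $s_\alpha q=q$, so this last commutator vanishes there. Thus $[S_\lambda,S_\mu]$ is regular on $T^\vee$.

Being a polynomial in the $c_\alpha$, it has finite limits along all translates of generic one-parameter subgroups. It is therefore constant, and so is $[N_\lambda,N_\mu]$. Letting all $q^{\alpha^\vee}$ with $\alpha>0$ tend to zero shows that the constant is $[\lambda,\mu]=0$.
\end{proof}

\subsection{The exotic connection}

Consider the exotic case with $n\geq2$. The operator $K_n$ commutes with $\sigma_w$ for $w\in S_{n-1}$. Hence $\sigma_wK_i\sigma_w^{-1}=K_{w(i)}$ for all $w\in S_n$.

\begin{lem}\label{braid}
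For $i\neq j$ we have $[K_i+t\sigma_{ij},K_j]=0$.
\end{lem}

\begin{proof}
We may take $(i,j)=(n-1,n)$. Write $\sigma=\sigma_{n-1,n}$, $K=K_n$ and $J=\sigma K\sigma+t\sigma$. Let $s$ exchange $x_{n-1}$ and $x_n$, and let a bar denote the substitution $x_n\mapsto-x_n$.

Both $J$ and $K$ are self-adjoint, and $K^2=-(t_0+t_1)K$. So $\KK$ is the orthogonal sum of the two eigenspaces of $K$, and it suffices to show that $J$ preserves $\ker K=\{f:\bar f=f\}$.

Put
$$
a=\frac t{x_{n-1}-x_n},\qquad \kappa=\frac{(t_0-x_n)(t_1-x_n)}{2x_n},\qquad \kappa'=s(\kappa).
$$
Then $\sigma=a+(1-a)s$ and $Kf=\kappa(f-\bar f)$. We have the identity
\begin{equation}\label{identity}
(a+\bar a)\kappa'-a\kappa-\bar a\bar\kappa
=t\,\frac{(t_0t_1+x_{n-1}^2)-(t_0t_1+x_n^2)}{x_{n-1}^2-x_n^2}=t .
\end{equation}
Suppose $\bar f=f$, and put $g=s(f)$ and $f'=s(\bar g)$. Then $f'$ is also fixed by the bar. We have $Jf=\sigma h$, where
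$$
h=K\sigma f+tf=\big(\kappa(a-\bar a)+t\big)f+\kappa(1-a)\,g-\kappa(1-\bar a)\,\bar g .
$$
Using $s(a)=-a$, $s(\bar a)=\bar a$ and \eqref{identity}, we obtain
\begin{align*}
Jf={}&\big(\kappa'+a\bar a(\kappa'-\kappa-\bar\kappa)\big)f-(1-a)(1-\bar a)\kappa'f'\\
&-\bar a(1-a)\bar\kappa\,g-a(1-\bar a)\kappa\,\bar g .
\end{align*}
The bar fixes the first two terms and exchanges the last two.
\end{proof}

\begin{prop}\label{commute}
In both cases the operators $M_\lambda$ commute.
\end{prop}

\begin{proof}
In the ordinary case $M_\lambda-N_\lambda$ is a scalar function of $q$, and Lemma \ref{AKZ} applies.

In the exotic case write $N_i=N_{x_i}$ and $g_i=q_i/(1-q_i)$. Up to a scalar function, $M_{x_i}=N_i+g_iK_i$, and
$$
N_i=y_i+t\sum_{j\neq i}\frac{q_i}{q_j-q_i}\,\sigma_{ij},
\qquad y_i=x_i+t\sum_{j<i}\sigma_{ij}.
$$
By \eqref{hecke}, $\sigma_wy_i\sigma_w^{-1}=y_{w(i)}$. Since $y_1=x_1$ commutes with $K_n$, we get $[y_i,K_j]=0$ for $i\neq j$. Also $[\sigma_{ij},K_j]=[K_i,\sigma_{ij}]$, and $\sigma_{im}$ commutes with $K_j$ when $j\notin\{i,m\}$. Therefore, for $i\ne j$,
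\begin{align*}
[M_{x_i},M_{x_j}]
&=[N_i,N_j]+t\,\frac{g_jq_i-g_iq_j}{q_j-q_i}\,[\sigma_{ij},K_j]+g_ig_j[K_i,K_j]\\
&=[N_i,N_j]+g_ig_j\,[K_i+t\sigma_{ij},K_j].
\end{align*}
This is zero by Lemmas \ref{AKZ} and \ref{braid}.
\end{proof}

\section{Preliminaries on twisted invariants}\label{GW}

\subsection{Definitions}

The stack $\Mbar_{0,m}(\cB,\beta)$ is smooth and proper. Let $\pi$ be the projection from its universal curve and $f$ the universal map. Virtual localization with respect to $A$ \cite{GP} gives
$$
\langle\gamma_1,\dots,\gamma_m\rangle^X_{0,m,\beta}
=\int_{\Mbar_{0,m}(\cB,\beta)}\frac{\prod_i\ev_i^*\gamma_i}{\Eu(R\pi_*f^*E)},
$$
where $\Eu$ is the equivariant Euler class. These are twisted invariants in the sense of \cite{CG}. They depend only on the class of $E$ in $K$-theory, so we may assume $E=\bigoplus_{\alpha>0}E_\alpha$.

They satisfy the WDVV, divisor and fundamental class equations. In particular the operators \eqref{defZ} commute, each $Z_\beta$ is self-adjoint and $P^W$-linear, and $Z_\beta(1)=0$. On $\Mbar_{0,2}(\cB,\beta)$ we have
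\begin{equation}\label{Zformula}
Z_\beta(\gamma)=\ev_{1*}\big(\ev_2^*\gamma\cdot\Eu(\cV_\beta)\big),
\qquad \cV_\beta=\ev_1^*E-R\pi_*f^*E .
\end{equation}
The rank of $\cV_\beta$ is $c_1(\cB)\cdot\beta$, and the relative dimension of $\ev_1$ is one less. So $Z_\beta$ is homogeneous of degree $1$.

\subsection{Polynomiality}

The bundle $E$ can have summands of positive degree on a curve, so $\Eu(\cV_\beta)$ could have denominators. The symmetry of the weights under $W$ rules this out.

\begin{lem}\label{concave}
On each component of $\Mbar_{0,2}(\cB,\beta)^T$, the class $\Eu(\cV_\beta)$ is a product of linear forms in the equivariant parameters, with nonnegative exponents.
\end{lem}

\begin{proof}
The components are indexed by decorated trees \cite{Kontsevich,GP}. A vertex $v$ is sent to a fixed point $w_v\in W$. An edge $e$ is a curve $C_e\cong\PP^1$ covering the $T$-invariant curve that joins two fixed points $w$ and $ws_\alpha$, with $\alpha>0$. This invariant curve has class $\alpha^\vee$.

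The contracted components have genus $0$, so the normalization sequence gives
$$
R\pi_*f^*E=\sum_e\chi(C_e,f^*E)-\sum_v(\operatorname{val}(v)-1)\,E|_{w_v},
$$
where $\operatorname{val}(v)$ is the number of edges at $v$. Every term has the rational Chern classes of a trivial bundle with torus weights.

Root the tree at the vertex carrying the first marked point, and let $w_e$ be the image of the end of $e$ nearer to the root. Then
$$
\cV_\beta=\sum_e\big(E|_{w_e}-\chi(C_e,f^*E)\big).
$$
We show that each summand is a sum of weights with nonnegative multiplicities.

Fix $e$ and its root $\alpha$. Write $E=E'\oplus E''$, where $E'$ is the sum of the $E_\gamma$ with $s_\alpha\gamma>0$. These $\gamma$ are permuted by $s_\alpha$, so $E'$ has the same character at $w$ and at $ws_\alpha$. By the fixed point formula on $C_e$, it has the same Euler characteristic as the trivial bundle with that character. Hence $\chi(C_e,f^*E')=E'|_{w_e}$.

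If $\gamma>0$ and $s_\alpha\gamma<0$, then $(\gamma,\alpha^\vee)>0$. So $f^*E''$ is a sum of line bundles of negative degree. The summand for $e$ is therefore $E''|_{w_e}+H^1(C_e,f^*E'')$.
\end{proof}

\begin{prop}\label{poly}
The operator $Z_\beta$ maps $P$ to $P$.
\end{prop}

\begin{proof}
The ring $H=H^*_{T\times A}(\cB)$ is free over $H^*_{T\times A}(pt)$, and $P=H^W$. For $\gamma\in P$, consider the coordinates of $Z_\beta(\gamma)$ in a basis of $H$.

The class $\Eu(\cV_\beta)$ is defined after inverting linear forms $\tau+\nu$, where $\tau$ is one of the parameters of $A$ and $\nu\in\gt^*$. Since $\ev_1$ is proper, the denominators of the coordinates are products of such forms.

Now compute \eqref{Zformula} by $T$-localization. The normal bundles of the fixed loci, in $\Mbar_{0,2}(\cB,\beta)$ and in $\cB$, contribute denominators that are products of nonzero elements of $\gt^*$. By Lemma \ref{concave} there are no others.

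The two kinds of denominators are coprime, so $Z_\beta(\gamma)\in H$. It is $W$-invariant because the construction is $G$-equivariant.
\end{proof}

\section{Proof of Theorem \ref{formula}}\label{proof}

Expand $M_\lambda=\lambda+\sum_{\beta>0}(\lambda,\beta)q^\beta Z'_\beta$. Thus $Z'_\beta=K_\alpha/d$ if $\beta=d\alpha^\vee$, and $Z'_\beta=0$ if $\beta$ is not a multiple of a coroot. We must show that $Z_\beta=Z'_\beta$.

\subsection{Simple roots}

We use the Aspinwall--Morrison formula \cite{Manin,Voisin}:
\begin{equation}\label{AM}
\int_{\Mbar_{0,0}(\PP^1,d)}c_{2d-2}\big(R^1\pi_*f^*\cO(-1)^{\oplus2}\big)=\frac1{d^3}.
\end{equation}

\begin{lem}\label{rankone}
If $\alpha$ is simple, then $Z_{d\alpha^\vee}=K_\alpha/d$ for all $d\geq1$.
\end{lem}

\begin{proof}
Let $p:\cB\to\cB_\alpha$ be the $\PP^1$-fibration over the partial flag variety attached to $\alpha$. Curves of class $d\alpha^\vee$ lie in its fibers. Since $s_\alpha$ permutes $R_+\setminus\{\alpha\}$, the class $E-E_\alpha$ is pulled back from $\cB_\alpha$ and contributes nothing to $\cV_{d\alpha^\vee}$. Hence
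$$
Z_{d\alpha^\vee}(\gamma)=\varphi_\alpha\,
\ev_{1*}\big(\ev_2^*\gamma\cdot\Eu(R^1\pi_*f^*E_\alpha)\big).
$$

If $E_\alpha$ has rank $2$, put $F=E_\alpha$ and $\epsilon=1$. If it has rank $1$, it is the relative cotangent bundle of $p$. In that case let
$$
0\to E_\alpha\to F\to\cO\to0
$$
be the relative Euler sequence, with all terms scaled by $t_\alpha$, and put $\epsilon=t_\alpha$. In either case $F$ restricts to $\cO(-1)^{\oplus2}$ on the fibers, and
$$
\Eu(R^1\pi_*f^*E_\alpha)=\epsilon\,\Eu(R^1\pi_*f^*F),
\qquad K_\alpha=\epsilon\,\varphi_\alpha\partial_\alpha .
$$

Both $Z_{d\alpha^\vee}$ and $K_\alpha$ are linear over $P^{s_\alpha}=H^*_{G\times A}(\cB_\alpha)$ and kill $1$. It remains to compare them on a weight $\omega$ with $(\omega,\alpha^\vee)=1$.

Forgetting the second marked point turns $\ev_2^*\omega$ into the factor $d$. The pushforward of $\Eu(R^1\pi_*f^*F)$ from $\Mbar_{0,1}(\cB,d\alpha^\vee)$ to $\cB$ has degree $0$. It is thus a number, which can be computed nonequivariantly on one fiber of $p$. By \eqref{AM} and the divisor equation it equals $d\cdot d^{-3}$. So $Z_{d\alpha^\vee}(\omega)=\epsilon\varphi_\alpha/d=K_\alpha(\omega)/d$.
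\end{proof}

\subsection{Induction on the degree}

Suppose $Y=Z_\beta-Z'_\beta$ is nonzero, and choose $\beta$ of least height with this property. By Lemma \ref{Kprops} and Section \ref{GW}, $Y$ is a self-adjoint $P^W$-linear endomorphism of $P$. It has degree $1$ and kills $1$.

The coefficient of $q^\beta$ in $[\lambda\circ{},\mu\circ{}]=0$ is
$$
\big[(\mu,\beta)\lambda-(\lambda,\beta)\mu,\ Z_\beta\big]
+\sum_{\beta_1+\beta_2=\beta}(\lambda,\beta_1)(\mu,\beta_2)\,[Z_{\beta_1},Z_{\beta_2}]=0,
$$
where $\beta_1,\beta_2>0$. By Proposition \ref{commute}, the operators $Z'$ satisfy the same equation. The two sums agree by the choice of $\beta$. So $Y$ commutes with multiplication by every $\nu$ in the hyperplane $\beta^\perp\subset\gt^*$.

Extend $Y$ to a $\KK^W$-linear endomorphism of $\KK$. By Galois theory it has a unique expression $Y=\sum_{w}b_w\,w$ with $b_w\in\KK$. Then
$$
[\nu,Y]=\sum_wb_w\,(\nu-w\nu)\,w .
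$$
So $b_w=0$ unless $w$ fixes $\beta^\perp$ pointwise. The only such elements are the identity and, if $\beta=d\alpha^\vee$, the reflection $s_\alpha$. Since $Y\neq0$ and $Y(1)=0$, we must have $\beta=d\alpha^\vee$ and
$$
Y=b\,\partial_\alpha,\qquad b=\tfrac12Y(\alpha).
$$

Thus $b$ is a nonzero element of $P$ of degree $2$. Lemma \ref{adjoint} gives $\ell(s_\alpha)\leq2$. Reflections have odd length, so $\alpha$ is simple. This contradicts Lemma \ref{rankone}, and Theorem \ref{formula} is proved. \qed

\section{The Heckman--Opdam system}\label{hyper}

\subsection{The commuting operators}

We consider differential operators on $\gt^*$ that have an expansion
\begin{equation}\label{expansion}
D=\sum_\beta e^{-\beta}p_\beta(\eth),
\end{equation}
where $\beta$ runs over sums of elements of $\Sigma_+$ and each $p_\beta$ is a polynomial in the constant vector fields. We call $p_0$ the constant term. The constant term of $L(k)$ is $l(\eth)=\Delta+2\eth_{\rho(k)}$.

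By \cite{HO,Opdam} (see also \cite[Part I, Chapter 1]{HS}), for each $f\in\Sym(\gt^*)^W$ there is an operator $L_f$ of the form \eqref{expansion} that commutes with $L(k)$ and has constant term $f(\eth+\rho(k))$. The \emph{Heckman--Opdam system} with spectral parameter $\xi\in\gt$ is
$$
L_f\,F=f(\xi)\,F\qquad\text{for all }f\in\Sym(\gt^*)^W .
$$

\begin{lem}\label{unique}
An operator \eqref{expansion} that commutes with $L(k)$ is determined by its constant term.
\end{lem}

\begin{proof}
Suppose $p_0=0$ and $D\neq0$. Take $\beta$ of least height with $p_\beta\neq0$. The coefficient of $e^{-\beta}$ in $[L(k),D]$ is $(l(\eth-\beta)-l(\eth))\,p_\beta(\eth)$, which is nonzero.
\end{proof}

\subsection{Main result revisited}

Let $o$ be the point at which $q^{\alpha^\vee}=0$ for all simple $\alpha$. Let $\cA$ be the ring of rational functions of $q$ that are regular on $U$ and at $o$, tensored with $H^*_A(pt)$. Let $\cD$ be the ring of differential operators generated by $\cA$ and the $d_\lambda$.

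The \emph{quantum $D$-module} is $Q=\cA\otimes\Sym(\gt^*)$, with $d_\lambda$ acting by
$$
\sD_\lambda=d_\lambda+\lambda\circ{}-(\lambda,\varrho).
$$
The last term accounts for the gauge factor $q^{-\varrho}$. The operators $\sD_\lambda$ commute with each other and with $\Sym(\gt^*)^W$. For a polynomial $f$ put $f^-(x)=f(-x)$.

\begin{thm}\label{detailed}
Let $X$ be a Springer bundle.
\begin{enumerate}
\item The map $\cD\to Q$, $D\mapsto D\cdot1$, is an isomorphism.
\item For $f\in\Sym(\gt^*)^W$, let $\eta(f)\in\cD$ be the operator with $\eta(f)\cdot1=f$. Under the substitution \eqref{dict1} or \eqref{dict2}, $\eta(f)$ becomes $L_{f^-}$.
\item The module $Q$ is closed under the quantum product. It is the polynomial algebra over $\cA$ on a basis of divisor classes.
\end{enumerate}
\end{thm}

The proof takes up the next four subsections.

\subsection{The unit is cyclic}

Filter $Q$ by the degree in $\Sym(\gt^*)$, with $\cA$ in degree $0$. On the associated graded module, $\sigma_w$ acts as $w$ and has degree $0$. In the ordinary case, $\sD_\lambda$ therefore acts there as multiplication by $\lambda$.

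In the exotic case $K_i$ has degree $1$, with leading term $\frac12x_i(1-s_{2x_i})$. On the associated graded module, $\sD_{x_i}$ thus multiplies a monomial $x^m$ by $x_i$ if $m_i$ is even, and by $x_i/(1-q_i)$ if $m_i$ is odd. Hence
$$
\prod_i\sD_{x_i}^{m_i}\cdot1=\prod_i(1-q_i)^{-\lfloor m_i/2\rfloor}\,x^m+\text{lower terms}.
$$
The functions $1-q_i$ are units of $\cA$. This proves (1) in both cases.

The same argument shows that the quantum monomials in a basis of divisors form an $\cA$-basis of $Q$. This proves (3).

\subsection{The Laplacian: ordinary case}

Let $\lambda_1,\dots,\lambda_r$ be an orthonormal basis of $\gt^*$ and $C=\sum\lambda_i^2$. We use the form to identify $\gt$ with $\gt^*$. We claim that in both cases
\begin{equation}\label{casimir}
\eta(C)=L(k)+|\varrho|^2 .
\end{equation}

In the ordinary case $\varrho=\frac12\sum_{\alpha>0}t_\alpha\alpha^\vee$. Put $\lambda^\natural=\lambda-(\lambda,\varrho)=\sD_\lambda\cdot1$. For simple $\alpha$ we have $s_\alpha\varrho=\varrho-t_\alpha\alpha^\vee$, which gives $\sigma_\alpha(\lambda^\natural)=(s_\alpha\lambda)^\natural$. The same identity then holds for all reflections, so
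$$
K_\alpha(\lambda^\natural)=-t_\alpha(\lambda,\alpha^\vee)\,\alpha^\natural .
$$
We also have $\sum_i(\lambda_i^\natural)^2=C-|\varrho|^2-2\varrho^\natural$ and $|\alpha^\vee|^2\alpha=2\alpha^\vee$. Theorem \ref{formula} now gives
$$
\sum_i\sD_{\lambda_i}^2\cdot1
=C-|\varrho|^2-\sum_{\alpha>0}t_\alpha\,
\frac{1+q^{\alpha^\vee}}{1-q^{\alpha^\vee}}\,\sD_{\alpha^\vee}\cdot1 .
$$
Under \eqref{dict1}, $d_\lambda$ becomes $-\eth_\lambda$ and the fraction becomes $\coth(\alpha^\vee/2)$. This proves \eqref{casimir}.

\subsection{The Laplacian: exotic case}

Take the $x_i$ to be orthonormal. By \eqref{dict2}, the coordinates of $\varrho$ are $\varrho_i=t_0+(n-i)t$. Write $\sD_i=\sD_{x_i}$ and $z_i=x_i-\varrho_i=\sD_i\cdot1$. From the definition of $\sigma_{i,i+1}$ we get
$$
\sigma_w(z_i)=z_{w(i)},\qquad
\sigma_{i,i+1}(z_{i+1}^2)=z_i^2+t(z_i-z_{i+1}).
$$
Moreover $K_n(z_n)=z_n^2+(t_0-t_1)z_n$ and $K_i(z_i)=\sigma_{i,i+1}\big(K_{i+1}(z_{i+1})\big)$. Descending induction on $i$ gives
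$$
K_i(z_i)=z_i^2+(t_0-t_1)z_i+t\sum_{j>i}(z_i-z_j).
$$
Insert this in \eqref{exoticf}, multiply by $1-q_i$ and sum over $i$:
$$
\sum_i(1-q_i)\sD_i^2\cdot1
=\sum_iz_i^2+(t_0-t_1)\sum_iq_iz_i
+2t\sum_{i<j}\frac{q_i(1-q_j)}{q_i-q_j}(z_i-z_j).
$$
On the other hand,
$$
\sum_iz_i^2=C-|\varrho|^2-2t_0\sum_iz_i-2t\sum_{i<j}z_i .
$$
Writing $\theta_i=q_i\,\partial/\partial q_i$, we conclude that
\begin{equation}\label{algebraic}
\begin{split}
\eta(C)-|\varrho|^2={}&\sum_i\Big((1-q_i)\theta_i^2+\big(2t_0+(t_1-t_0)q_i\big)\theta_i\Big)\\
&-2t\sum_{i\neq j}\frac{q_j(1-q_i)}{q_i-q_j}\,\theta_i .
\end{split}
\end{equation}

Now put $q_i=-\sinh^{-2}(u_i/2)$ and $\eth_i=\partial/\partial u_i$. Then $1-q_i=\coth^2(u_i/2)$ and $\eth_i=-\coth(u_i/2)\,\theta_i$. It follows that
\begin{gather*}
\eth_i^2=(1-q_i)\theta_i^2-\tfrac12q_i\theta_i,\\
\coth(u_i/2)\,\eth_i=-(1-q_i)\theta_i,\qquad
2\coth(u_i)\,\eth_i=-(2-q_i)\theta_i,\\
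\Big(\coth\frac{u_i-u_j}2+\coth\frac{u_i+u_j}2\Big)\eth_i
=\frac{2q_j(1-q_i)}{q_i-q_j}\,\theta_i .
\end{gather*}
So the operator \eqref{HO} for $BC_n$ equals \eqref{algebraic} provided that
$$
k_{u_i}+2k_{2u_i}=-2t_0,\qquad k_{u_i}+k_{2u_i}-\tfrac12=t_1-t_0,\qquad k_{u_i\pm u_j}=-t .
$$
These conditions are equivalent to the choice of $k$ in \eqref{dict2}. This proves \eqref{casimir}.

\subsection{The higher integrals}

Since $\cD$ commutes with $\Sym(\gt^*)^W$, we have $\eta(f)\eta(g)\cdot1=fg$. So the operators $\eta(f)$ commute with each other. By \eqref{casimir} they commute with $L(k)$.

The coefficients of $\eta(f)$ are regular at $o$. Modulo the functions that vanish at $o$, the operator $\sD_\lambda$ is multiplication by $\lambda-(\lambda,\varrho)$. Hence the term of $\eta(f)$ of order zero in $q$ is $f(d+\varrho)$.

In the ordinary case this says directly that $\eta(f)$ has the form \eqref{expansion}, with constant term
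$$
f(-\eth+\varrho)=f^-(\eth+\rho(k)).
$$
In the exotic case,
$$
q_i=\frac{-4e^{-u_i}}{(1-e^{-u_i})^2},\qquad
\theta_i=-\frac{1-e^{-u_i}}{1+e^{-u_i}}\,\eth_i .
$$
So the coordinates $q_i/q_{i+1}$ and $q_n$ at $o$ are series in the $e^{-\beta}$ without constant term, and the same conclusion holds. Lemma \ref{unique} gives $\eta(f)=L_{f^-}$, which completes the proof of Theorem \ref{detailed}. \qed

\subsection{Proof of Theorem \ref{qde}}

At the given parameters the class $\varphi$ is invertible, so the pairing is defined and nondegenerate. A flat section $\psi$ of $\nabla$ defines the functional $\gamma\mapsto q^{-\varrho}(\gamma,\psi)$ on the specialization of $Q$. Since $\lambda\circ{}$ is self-adjoint,
$$
d_\lambda\big(q^{-\varrho}(\gamma,\psi)\big)=q^{-\varrho}(\sD_\lambda\gamma,\psi).
$$
In this way flat sections correspond bijectively to $\cD$-linear maps from the specialization of $Q$ to holomorphic functions.

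By Theorem \ref{detailed}, this specialization is the quotient of $\cD$ by the left ideal generated by the $L_{f^-}-f(a)$. Such a map is therefore the same as its value $F$ at $1$, subject to $L_fF=f(-a)F$ for all $f$. \qed

\section{The limit $t_1\to\infty$}\label{conf}

We prove Theorem \ref{limit} by the argument used for the Toda limit in \cite{BMO}. Let $E_1=\bigoplus_i\cO(-x_i)$ be the part of $E$ scaled by $t_1$. The invariants of $X_1$ are those of $X_2$ with $E_1$ omitted.

The contribution of $E_1$ to $\cV_\beta$ has rank $|\beta|=(x_1+\dots+x_n,\beta)$. On each $T$-fixed component, its Euler class is $t_1^{|\beta|}(1+O(t_1^{-1}))$. By \eqref{Zformula},
$$
Z^{X_1}_\beta=\lim_{t_1\to\infty}t_1^{-|\beta|}Z^{X_2}_\beta .
$$
So quantum multiplication on $X_1$ is obtained from \eqref{exoticf} by substituting $q_i/t_1$ for $q_i$ and letting $t_1\to\infty$.

The terms containing $\sigma_{ij}-1$ depend only on the ratios $q_i/q_j$ and do not change. The last term has the limit
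$$
\lim_{t_1\to\infty}\frac{q_i}{t_1-q_i}\,K_i
=q_i\,\sigma_{in}\,(t_0-x_n)\,\partial_{2x_n}\,\sigma_{in}.
$$
This is the case $\ell=1$. Repeating the argument with $t_0$ gives the case $\ell=0$. \qed

\end{document}
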